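# The orthogonality relation and the weighted Sato–Tate law for Maass forms on PGL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$ we prove Zhou's orthogonality relation for Hecke–Maass cusp forms on $\mathrm{SL}_n(\mathbb Z)$, with weights $1/L(1,\mathrm{Ad})$, under a mild regularity condition on the cutoff. This makes the weighted vertical Sato–Tate law unconditional in every rank. For analytic cutoffs we save $T^{n-1-\varepsilon}$, a saving previously known for general $n$ only under three conjectures. We also treat sharp cutoffs and spectral windows of radius $T^\varepsilon$.

## 1. Introduction

Let $\phi$ run over the Hecke–Maass cusp forms for $\mathrm{SL}_n(\mathbb Z)$. Write $A_\phi(m)$, $m\in\mathbb N^{n-1}$, for the Fourier coefficients, with $A_\phi(1,\dots,1)=1$, and $\alpha_\phi(p)$ for the Satake parameter. Let $\mathfrak a=\{\nu\in\mathbb R^n:\sum\nu_i=0\}$. The Langlands parameter $\mu_\phi$ lies in the strip $\mathcal S=\{\mu\in\mathfrak a_{\mathbb C}:|\mathrm{Re}\,\mu_i|\le\frac12\}$, and the Laplace eigenvalue is $\lambda(\mu)=\frac{n^3-n}{24}-\frac12\sum\mu_i^2$. Put
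$$d=d(n)=\tfrac{n(n+1)}2-1,\qquad d_0=\tfrac{n(n-1)}2=d-(n-1).$$
There are $\asymp T^d$ forms with $\|\mu_\phi\|\le T$.

Zhou [Zh] conjectured that, for cutoffs $h_T$ to this range,
$$\frac{\sum_\phi A_\phi(m)\overline{A_\phi(m')}\,h_T(\mu_\phi)/L(1,\phi,\mathrm{Ad})}{\sum_\phi h_T(\mu_\phi)/L(1,\phi,\mathrm{Ad})}\longrightarrow\delta_{m,m'}.\tag{1}$$
His main theorem deduces from (1) that the weighted $\alpha_\phi(p)$ equidistribute for the Sato–Tate measure. It is conditional for $n\ge4$.

### Previous results

- Versions of (1) are known for $n=2$ [Br], for $n=3$ [Bl1, GK1, BBR], and for $n=4$ with a particular test function [GSW1, Wo].
- For general $n$, Goldfeld, Stade and Woodbury [GSW2] treat $A_\phi(m_1,1,\dots,1)$ with a particular test function. Their relative error is $(m_1m_1')^{(n^2+13)/4}T^{-(n-1)+\varepsilon}$. They assume the Ramanujan conjecture at infinity. For $n>5$ they also assume the Ishii–Stade conjecture and a uniform lower bound for $|L(1+it,\pi\times\pi')|$.
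- Thorner [Th] proved such a lower bound when $\pi'$ is fixed. In the continuous spectrum, however, both $\pi$ and $\pi'$ vary.
- Jana [Ja] proved variants for families ordered by conductor. They either include the continuous spectrum or impose a supercuspidal local component.
- The unweighted problem, which has a different limit measure, is solved in [MT, FM].

### New results

Implied constants depend only on $n$ and $\varepsilon$ unless indicated, and $T\ge2$. Put
$$\beta(\nu)=\prod_{i<j}(\nu_i-\nu_j)\tanh\tfrac{\pi(\nu_i-\nu_j)}2,\qquad C(m,m')=\prod_{i=1}^{n-1}(m_im_i')^{1+\frac12\min(i,n-i)},$$
$$\mathcal E(h)=\sum_\phi\frac{A_\phi(m)\overline{A_\phi(m')}}{L(1,\phi,\mathrm{Ad})}h(\mu_\phi)-\delta_{m,m'}\,c_n\int_{\mathfrak a}h(i\nu)\beta(\nu)\,d\nu .$$
Here $c_n>0$ is the constant of Lemma 10. All test functions are symmetric in $\mu_1,\dots,\mu_n$, and we use the size condition
$$|h(\mu)|\le(1+\|\mu\|/T)^{-d-1}.\tag{2}$$

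**Theorem 1.** Let $n\ge4$. If $h$ is holomorphic and satisfies (2) on the tube $\|\mathrm{Re}\,\mu\|\le2\sqrt n$, then for all $m,m'$,
$$\mathcal E(h)\ll C(m,m')\,T^{d-(n-1)+\varepsilon}.$$

For large even $R$, the test function $h_{T,R}$ of [GSW2] is admissible after rescaling. So their error term holds unconditionally, with the exponent $(n^2+13)/4$ lowered to $3/2$.

For a function $h$ on $\mathcal S$, let $\mathrm{osc}_h(\nu)$ be its oscillation on $\{\mu\in\mathcal S:\|\mathrm{Im}\,\mu-\nu\|<1\}$. Put
$$\Omega(h)=\int_{\mathfrak a}\mathrm{osc}_h(\nu)(1+\|\nu\|)^{d_0}d\nu .$$

**Theorem 2.** Let $n\ge4$. If $h$ is Borel and satisfies (2) on $\mathcal S$, then $\mathcal E(h)\ll C(m,m')\,(T^{d_0+\varepsilon}+\Omega(h))$.

**Corollary 3 (weighted Sato–Tate law).** Let $n\ge4$, and let $h_T\ge0$ be as in Theorem 2. Put $M_T=\int h_T(i\nu)\beta(\nu)d\nu$. Suppose that $M_T\gg T^{d_0+\eta}$ for some $\eta>0$, and that $\Omega(h_T)=o(M_T)$. Then (1) holds. Moreover, for distinct primes $p_1,\dots,p_s$ and continuous $f$,
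$$\frac{\sum_\phi f(\alpha_\phi(p_1),\dots,\alpha_\phi(p_s))\,h_T(\mu_\phi)/L(1,\phi,\mathrm{Ad})}{\sum_\phi h_T(\mu_\phi)/L(1,\phi,\mathrm{Ad})}\longrightarrow\int_{\mathrm{SU}(n)^s}f .$$
If $f$ is a fixed polynomial in characters and their conjugates, the errors are as follows.

| Cutoff $h_T$ | Error |
|---|---|
| $e^{-\lambda/T^2}$ | $O(T^{-(n-1)+\varepsilon})$ |
| indicator of $\lambda\le T^2$ | $O(T^{-1})$ |
| indicator that $\mathrm{Im}\,\mu$ is within $H$ of a permutation of $T\nu_0$ | $O(H^{-1})$ |

In the last row, $\nu_0\in\mathfrak a$ is fixed with distinct coordinates, and $T^\eta\le H\le T$.

The first two rows are Zhou's two examples. His conjecture as worded imposes no regularity on $h_T$, but some must be intended. Otherwise, if the spectrum is simple, one could choose $h_T(\mu_\phi)\in\{1,2\}$ according to the sign of $\mathrm{Re}\,A_\phi(2,1,\dots,1)$.

The main tool is a large sieve for the adjoint coefficients. Let $\omega$ be the spectral measure of the Kuznetsov formula, defined in §2. It gives $\phi$ the mass $1/L(1,\phi,\mathrm{Ad})$ and includes the continuous spectrum.

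**Theorem 4.** For $n\ge4$ and complex numbers $b_m$,
$$\int_{\|\mu_\Pi\|\le T}\Big|\sum_{m\le T^{n-1}}b_mA_\Pi(m,1,\dots,1,m)\Big|^2d\omega(\Pi)\ll T^{d+\varepsilon}\sum_m|b_m|^2 .$$

**Corollary 5.** Let $n\ge4$. Among the $\phi$ with $\|\mu_\phi\|\le T$:

(a) at most $O_\eta(T^{d-(n-1)})$ satisfy $L(1,\phi,\mathrm{Ad})\le T^{-\eta}$, for any $0<\eta<1$;

(b) at most $O_{p,\varepsilon}(T^{d-4(n-1)\sigma+\varepsilon})$ satisfy $\max_i|\alpha_{\phi,i}(p)|\ge p^\sigma$, for any $0\le\sigma\le\frac12$.

For comparison, Sarnak's density hypothesis for this family (see [AJ]) corresponds to the exponent $d-(n+2)\sigma$.

### Method

We do not prove the missing lower bound for Rankin–Selberg $L$-functions. Instead we show that each Eisenstein series satisfies one of two alternatives. Either its weight is controlled by weights of lower rank, or its Hecke eigenvalues at primes are abnormally small. Theorem 4 shows that the second case is rare.

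Several ingredients adapt known ideas. The localized test function and the role of the Weyl element of type $(1,n-2,1)$ follow [Ne, Bl2, AB, ABN]; see also [AJ]. Averaging Kloosterman sums over a torus is due to Stevens [Ste]. That a small $L$-value at 1 forces small coefficients at primes is familiar from the theory of Siegel zeros, and is also used in [Th]. Lemma 11 uses a device from Turán's power sum method.

## 2. Notation and quoted results

Let $G=\mathrm{GL}_n$, with centre $Z$, upper unipotent subgroup $N$, modular character $\delta$, and $K_p=G(\mathbb Z_p)$. Let $\psi$ be the standard character of $\mathbb Q\backslash\mathbb A$, with $\psi_\infty(x)=e^{2\pi ix}$. Put $\psi(u)=\psi(\sum u_{i,i+1})$ on $N$.

Let $\mathcal A=\mathcal A_n$ be the set of $\Pi=\pi_1\boxplus\dots\boxplus\pi_r$ with the following properties: each $\pi_j$ is unitary cuspidal on $\mathrm{GL}_{n_j}$ and unramified at all primes, $\Pi$ has trivial central character, and $\Pi_\infty$ has an $\mathrm{SO}(n)$-fixed vector. The case $r=1$ gives the forms $\phi$. Let $\mathcal A(T)$ be the part with $\|\mu_\Pi\|\le T$.

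Write $\pi_j=\pi_j^0\otimes|\det|^{it_j}$, where $\pi_j^0\in\mathcal A_{n_j}$ and $\sum n_jt_j=0$. Let $d\Pi$ be counting measure in the $\pi_j^0$ times Lebesgue measure in $t$. We discard the null set where two of the $\pi_j$ coincide. Put
$$\mathcal L(\Pi)=\prod_jL(1,\pi_j,\mathrm{Ad})\prod_{j\ne k}L(1,\pi_j\times\tilde\pi_k),\qquad L(1,\pi,\mathrm{Ad})=\operatorname*{Res}_{s=1}L(s,\pi\times\tilde\pi).$$

We use the following standard results.

**(A) Kirillov model** [JS, Ba, Ke]. On the Whittaker model of $\Pi_\infty$, the norm $\|W\|^2=\int_{N_{n-1}\backslash \mathrm{GL}_{n-1}(\mathbb R)}|W|^2$ is $G(\mathbb R)$-invariant. Every element of $C_c^\infty(N_{n-1}\backslash\mathrm{GL}_{n-1}(\mathbb R),\psi)$ is the restriction of a smooth vector.

**(B) Whittaker coefficients** [JS, Sh]; see also [GSW2]. In Langlands' spectral decomposition, residual data have no generic Fourier coefficients. The cusp form or Eisenstein series attached to $v\in\Pi_\infty$ has Whittaker function
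$$\kappa\,\mathcal L(\Pi)^{-1/2}\,W_v(g_\infty)\prod_pW_p(g_p).$$
Here $v\mapsto W_v$ is an isometry, $W_p$ is spherical with $W_p(1)=1$, and $\kappa>0$ depends only on $(n_1,\dots,n_r)$.

We let $d\omega$ be the multiple of $\kappa^2\mathcal L(\Pi)^{-1}d\Pi$ that gives $\phi$ the mass $1/L(1,\phi,\mathrm{Ad})$.

With $\tilde m=\mathrm{diag}(m_1\cdots m_{n-1},\dots,m_1,1)$ we have $A_\Pi(m)=\prod_p\delta_p^{-1/2}(\tilde m)W_p(\tilde m)$. By the Casselman–Shalika formula, the $A_\Pi(p^{l_1},\dots,p^{l_{n-1}})$ are the irreducible characters of $\mathrm{SL}_n(\mathbb C)$ evaluated at $\alpha_\Pi(p)$.

**(C) Bounds towards Ramanujan** [LRS]. With $\theta=\frac12-\frac1{n^2+1}$, we have $|\mathrm{Re}\,\mu_i|\le\theta$ and $p^{-\theta}\le|\alpha_i(p)|\le p^\theta$. Hence $A_\Pi(m)\ll\prod m_i^{\min(i,n-i)/2}$. By unitarity, $\bar\mu$ is a permutation of $-\mu$, and $\bar\alpha$ is a permutation of $\alpha^{-1}$.

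**(D) Rankin–Selberg theory and convexity** [Li]. Let $\Pi\in\mathcal A(T)$. The function $L(s,\pi_k\times\tilde\pi_j)$ is entire, except for a simple pole at $s_0=1+i(t_j-t_k)$ when $\pi_j^0=\pi_k^0$. For $\mathrm{Re}\,s\ge\frac12$ it is
$$\ll(1+|s-s_0|^{-1})(T+|s|)^{\frac12n_jn_k\max(1-\mathrm{Re}\,s,\,0)+\varepsilon}.$$
In particular $L(1,\pi_j,\mathrm{Ad})\ll T^\varepsilon$. The Dirichlet coefficients $a_\Pi(l)$ of $L(s,\Pi\times\tilde\Pi)$ are multiplicative and nonnegative, and
$$a_\Pi(p)=|\mathrm{tr}\,\alpha_\Pi(p)|^2=1+A_\Pi(p,1,\dots,1,p).$$

**(E) Local Weyl bound** [LM, §4]. Put $\tilde\beta(\mu)=\prod_{i<j}(1+|\mathrm{Im}(\mu_i-\mu_j)|)$. The number of $\phi$ with $\|\mathrm{Im}\,\mu_\phi-\nu\|\le1$ is $O(\tilde\beta(i\nu))$. This is proved there for $\Gamma(3)$, which implies it for $\mathrm{SL}_n(\mathbb Z)$.

**(F) Relevant cells** [Fr]. Only block anti-diagonal Weyl elements with identity blocks contribute to the Kuznetsov formula. When both characters equal $\psi$, the contributing double cosets $N\gamma N$ have $\gamma$ block anti-diagonal with scalar blocks. We call such $\gamma$ *relevant*.

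## 3. The large sieve

In §3.1 and §3.2 we allow any $n\ge2$. We may assume that $T$ is large.

Call $g\in G(\mathbb R)$ *near 1* if $g_{ij}-\delta_{ij}=O(T^{j-i-1})$. Equivalently, $\tau^{-1}g\tau=I+O(1/T)$ for $\tau=\mathrm{diag}(T^{-1},\dots,T^{-n})$. Products and inverses of such matrices are near 1.

### 3.1 The test function

Fix a smooth $\chi:\mathbb R\to[0,1]$ supported in $[-1,1]$, with $\chi(0)=1$, and a small constant $\epsilon_0>0$. For lower triangular $q\in\mathrm{GL}_{n-1}(\mathbb R)$ and $x\in\mathbb R^{n-1}$, put
$$f_1(q)=\prod_{j\le i<n}\chi\big(T^{i-j+1}(q_{ij}-\delta_{ij})\big),\qquad f_2(x)=\prod_{j<n}\chi\big(T^{n-j+1}x_j/\epsilon_0\big).$$
Let $E_{ij}$ be the matrix units and $\bar n(x)=I+\sum_{j<n}x_jE_{nj}$. The elements $q\bar n(x)$ parametrize an open dense subset of $ZN\backslash G(\mathbb R)$. The invariant measure there is $|\det q|^{-1}dq\,dx$, where $dq$ is right Haar measure. Define
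$$F(zuq\bar n(x))=\psi(u)\,|\det q|\,f_1(q)f_2(x),$$
extended by zero. On the support, $q\bar n(x)$ is near 1. We have $\int f_2\asymp T^{-d}$ and $\int|F|\asymp\|F\|^2\asymp T^{-d}\|f_1\|^2$.

**Lemma 6.** For $\Pi\in\mathcal A(T)$ there is a smooth $W\neq0$ in the Whittaker model of $\Pi_\infty$ with $|\langle F,W\rangle|^2\gg T^{-d}\|F\|^2\|W\|^2$.

*Proof.* By (A), choose $W$ with $W(uq)=\psi(u)f_1(q)$ on $\mathrm{GL}_{n-1}(\mathbb R)$. We claim that
$$\|\Pi(E_{nj})W\|\ll T^{n+1-j}\|W\|\qquad(j<n).\tag{3}$$
Given (3), we have $\|\Pi(\bar n(x))W-W\|\le\frac12\|W\|$ on the support of $f_2$ if $\epsilon_0$ is small. Hence
$$\mathrm{Re}\,\langle F,W\rangle=\int f_2(x)\,\mathrm{Re}\,\langle W,\Pi(\bar n(x))W\rangle\,dx\gg T^{-d}\|W\|^2 .$$
Since $\|W\|=\|f_1\|$, the lemma follows.

To prove (3), filter the enveloping algebra $\mathfrak U$ of $\mathfrak{gl}_n$ by $\deg E_{ij}=i-j+1$. Commutators lower the degree by one. Let $J$ be the right ideal generated by the $X-d\psi(X)$ with $X\in\mathrm{Lie}(N)$.

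By the Poincaré–Birkhoff–Witt theorem, $\mathfrak U/J$ is identified with the enveloping algebra of the lower triangular matrices. Reduction modulo $J$ does not raise degrees. On symbols it substitutes $2\pi\sqrt{-1}$ for $E_{i,i+1}$, and $0$ for $E_{ij}$ with $j>i+1$.

Let $z_k\in\mathfrak U$ be the symmetrization of the sum of the principal $k\times k$ minors of $(E_{ij})$. It is central, has degree $k$, and acts on $\Pi_\infty$ by a scalar $O(T^k)$. Its reduced symbol is a nonzero multiple of $E_{n,n+1-k}$ plus a polynomial in the $E_{ij}$ with $j\le i<n$ and the $E_{nj}$ with $j>n+1-k$.

So these symbols and the $E_{ij}$ with $j\le i<n$ generate all reduced symbols. Induction on the degree gives
$$E_{nl}\equiv\sum_a\zeta_a\mathcal D_a\pmod J,\qquad\deg\zeta_a+\deg\mathcal D_a\le n+1-l .$$
Here $\zeta_a$ is a polynomial in the $z_k$, and $\mathcal D_a$ is a monomial in the $E_{ij}$ with $j\le i<n$.

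The left derivative $(\mathcal D^LW)(g)=(\Pi(\mathcal D)\Pi(g)W)(1)$ vanishes for $\mathcal D\in J$. Therefore
$$(E_{nl}^LW)(q)=\sum_a\zeta_a(\Pi)\,(\mathcal D_a^Lf_1)(q).$$
For $j\le i<n$, in the coordinates $\xi_{ik}=T^{i-k+1}(q_{ik}-\delta_{ik})$, we have
$$E_{ij}^L=\sum_{k\le j}q_{jk}\frac{\partial}{\partial q_{ik}}=T^{i-j+1}\Big(\frac\partial{\partial\xi_{ij}}+\frac1T\sum_{k\le j}\xi_{jk}\frac\partial{\partial\xi_{ik}}\Big).$$
Thus $(E^L_{nl}W)(q)$ is $O(T^{n+1-l})$ and vanishes outside the support of $f_1$. Finally,
$$(\Pi(E_{nj})W)(q)=\sum_{l\le j}(q^{-1})_{jl}(E_{nl}^LW)(q),$$
and $(q^{-1})_{jl}\ll T^{l-j}$ on that support. This proves (3). ∎

### 3.2 Poincaré series

For $m\in\mathbb N$ let $a_m=\mathrm{diag}(m,1,\dots,1,m^{-1})$. Let $\varphi_{m,p}$ be supported on $ZNa_mK_p$, with $\varphi_{m,p}(zua_mk)=\psi(u)\delta_p(a_m)^{1/2}$. Note that $\delta_p(a_m)^{1/2}=|m|_p^{n-1}$. Put
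$$\Phi_m=F\otimes\bigotimes_p\varphi_{m,p},\qquad\mathcal P_m(g)=\sum_{\gamma\in ZN(\mathbb Q)\backslash G(\mathbb Q)}\Phi_m(\gamma g).$$

By unfolding and (B), the inner product of $\mathcal P_m$ with the form attached to $v\in\Pi_\infty$ is
$$\kappa\,\mathcal L(\Pi)^{-1/2}\,\overline{A_\Pi(m,1,\dots,1,m)}\,\langle F,W_v\rangle .$$
By Lemma 6, the sum of $|\langle F,W_v\rangle|^2$ over an orthonormal basis is $\gg T^{-d}\|F\|^2$. Bessel's inequality therefore gives
$$\int_{\mathcal A(T)}\Big|\sum_mb_mA_\Pi(m,1,\dots,1,m)\Big|^2d\omega\ll\frac{T^d}{\|F\|^2}\Big\|\sum_m\bar b_m\mathcal P_m\Big\|^2.\tag{4}$$
For $n<4$ we use only $m=1$.

On the other hand, put $N_\gamma=N\cap\gamma^{-1}N\gamma$. Unfolding and (F) give
$$\langle\mathcal P_m,\mathcal P_{m'}\rangle=\sum_\gamma O(\gamma),\qquad O(\gamma)=\int_{ZN_\gamma(\mathbb A)\backslash G(\mathbb A)}\Phi_m(\gamma g)\overline{\Phi_{m'}(g)}\,dg=\prod_vO_v(\gamma),$$
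where $\gamma$ runs over relevant elements modulo $Z(\mathbb Q)$. The identity contributes $\delta_{m,m'}\|F\|^2$.

Suppose $O(\gamma)\ne0$. After scaling $\gamma$ by a rational number, we have
$$a_m^{-1}\gamma a_{m'}\in N(\mathbb Q_p)K_pN(\mathbb Q_p)\ \text{ for all }p,\qquad\gamma\in N(\mathbb R)\,g\,N(\mathbb R)\ \text{ with }g\text{ near }1.\tag{5}$$
Indeed, the first condition can be arranged because $\mathbb A_f^\times=\mathbb Q^\times\hat{\mathbb Z}^\times$. It forces $\det\gamma=\pm1$. The scalar occurring at infinity is then $\pm1+O(1/T)$, and we choose the sign of $\gamma$ accordingly.

For $1\le k<n$, let $\nabla_k$ be the lower left $k\times k$ minor. It is bi-$N$-invariant. The corresponding block of $I$ has corank $\min(k,n-k)$. So (5) gives
$$mm'\nabla_k(\gamma)\in\mathbb Z,\qquad\nabla_k(\gamma)=\nabla_k(g)\ll T^{-k(n-k)-\min(k,n-k)}.\tag{6}$$

A noncentral relevant $\gamma$ has some $\nabla_k(\gamma)\ne0$. So for $m=m'=1$ only the identity contributes, and (4) gives
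$$\omega(\mathcal A_n(T))\ll T^{d(n)}.\tag{7}$$
This holds for all $n\ge2$, and trivially for $n=1$.

### 3.3 The remaining double cosets

From now on $n\ge4$. Let $m,m'\le\epsilon_1T^{n-1}$ with $\epsilon_1>0$ small. Put
$$\gamma_b=\begin{pmatrix}&&-1/b\\&I_{n-2}&\\b&&\end{pmatrix}.$$

**Lemma 7.** A noncentral relevant $\gamma$ satisfying (5) equals $\gamma_b$, where $c=mm'b$ is a nonzero integer and $b\ll T^{-n}$.

*Proof.* For $2\le k\le n-2$, the bound in (6) is $O(T^{-2(n-1)})$, so $\nabla_k(\gamma)=0$. This leaves three shapes.

Suppose $\gamma=\left(\begin{smallmatrix}&a\\zI_{n-1}&\end{smallmatrix}\right)$. Then $z=g_{n,n-1}\ll T^{-2}$. The nonzero integer $mm'z^{n-1}$ is then $O(\epsilon_1^2)$, which is impossible.

The shape $\left(\begin{smallmatrix}&zI_{n-1}\\b&\end{smallmatrix}\right)$ is excluded by applying the same argument to $\gamma^{-1}$, with $m$ and $m'$ exchanged.

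So $\gamma$ has blocks $a$, $zI_{n-2}$, $b$, from top to bottom. By (5), the unique nonzero maximal minor of the last $k$ rows of $a_m^{-1}\gamma a_{m'}$ is an integer. Thus $cz^{k-1}\in\mathbb Z$ for $1\le k\le n-1$, and hence $c(z-1)^{n-2}\in\mathbb Z$.

Write $g=u\gamma u'$. Then $g-I=u(\gamma-u'')u'$ with $u''\in N(\mathbb R)$, so
$$\nabla_{n-1}(g-I)=\pm b(z-1)^{n-2}.$$
Since $g$ is near 1, the left side is $O(T^{-2(n-1)})$. So the integer $c(z-1)^{n-2}$ is $O(\epsilon_1^2)$, and $z=1$. Finally $\det\gamma=1$ gives $a=-1/b$, and (6) gives $b\ll T^{-n}$. ∎

### 3.4 Orbital integrals

Let $\mathbf H\subset N$ be the Heisenberg group supported on the first row and last column. Then $N=N_{\gamma_b}\ltimes\mathbf H$. Over any local field, $I+bE_{n1}=e\gamma_be$ with $e=I+E_{1n}/b$, and $\psi(e)=1$. So for any left $(N,\psi)$-equivariant $\Phi$,
$$\int_{\mathbf H}\Phi(\gamma_bh)\overline{\psi(h)}\,dh=\int_{\mathbf H}\Phi\big(h^{-1}(I+bE_{n1})h\big)\,dh=|b|^{1-n}\int\Phi(I+vw)\,dv\,dw.\tag{8}$$
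Here $v$ is the last column of $h^{-1}$, and $w$ is $b$ times the first row of $h$. Thus $v_n=1$, $w_1=b$ and $wv=0$. The measure is $dv\,dw=dv_2\cdots dv_{n-1}\,dw_2\cdots dw_n$. The same substitution applies to $\int_{\mathbf H}|\Phi(\gamma_bh)|\,dh$.

The maximal minors of rows $i,\dots,n$ of a matrix are left $N$-invariant. For $I+vw$, the only ones that can be nonzero are the principal minor and those with column $l$ replaced by column $j$:
$$\Delta_i=1+\sum_{l\ge i}v_lw_l\qquad\text{and}\qquad\pm v_lw_j\quad(j<i\le l).\tag{9}$$
Note that $\Delta_1=\Delta_{n+1}=1$ and $v_iw_i=\Delta_i-\Delta_{i+1}$.

**Lemma 8.** Let $\gamma_b$ be as in Lemma 7, and let $p^k\,\|\,c$. Then:

(a) $O_\infty(\gamma_b)\ll\|F\|^2\,|b|^{1-n}\,T^{1-n}(\log T)^{n-2}$;

(b) $|O_p(\gamma_b)|\le|b|_p^{1-n}(k+1)^{n-2}$;

(c) if $p\nmid mm'$ and $k\ge1$, then $O_p(\gamma_b)\ll|b|_p^{1-n}(k+1)^{n-2}/p$.

*Proof.* (a) By (8), $O_\infty$ is $O(\|F\|^2|b|^{1-n})$ times the measure of the set of $(v,w)$ with $I+vw\in\pm Ng$ for some $g$ near 1. The minus sign is impossible, by Lemma 7 applied to $-\gamma_b$.

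By (9), the quantities $w_j$ for $j\ge2$, and $v_iw_i$ and $v_ib$ for $1<i<n$, are all $O(1/T)$. So $w_n$ contributes $O(1/T)$ to the measure. Each pair $(v_i,w_i)$ contributes
$$\ll\frac1T\int_{|w|\le1}\frac{dw}{\max(|b|,|w|)}\ll\frac{\log T}T,$$
since $|b|\ge1/(mm')$.

(b) We have
$$O_p=\delta_p(a_{m'})^{-1/2}\int_{\mathbf H}\varphi_{m,p}(\gamma_bha_{m'})\overline{\psi(h)}\,dh .$$
Conjugate $h$ by $a_{m'}$, which has Jacobian $\delta_p(a_{m'})$, and use $a_m^{-1}\gamma_ba_{m'}=\gamma_c$. This gives
$$|O_p|\le|mm'|_p^{n-1}|c|_p^{1-n}\,\mathrm{vol}(\mathcal K_c)=|b|_p^{1-n}\,\mathrm{vol}(\mathcal K_c),$$
where $\mathcal K_c=\{(v,w):w_1=c,\ I+vw\in NK_p\}$.

By (9), the $w_j$, $\Delta_i$, $v_iw_i$ and $v_ic$ are integral on $\mathcal K_c$. So each pair $(v_i,w_i)$ contributes at most $\int_{\mathbb Z_p}\max(|c|,|w|)^{-1}dw\le k+1$ to the volume.

(c) Now $|b|_p=p^{-k}$ and $O_p=|b|_p^{1-n}\int_{\mathcal K_b}\varphi_{1,p}(I+vw)\,dv\,dw$. Let $\mathcal K^\circ\subset\mathcal K_b$ be the subset where $\Delta_i$ and $\Delta_i-\Delta_{i+1}$ are units for all $1\le i\le n$.

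*The complement of $\mathcal K^\circ$ has measure $O((k+1)^{n-2}/p)$.* For the part where some $|w_i|<|b|$ with $1<i<n$, this follows from the computation in (b). On the rest, use the coordinates $\Delta_2,\dots,\Delta_n\in\mathbb Z_p$ and $w_2,\dots,w_{n-1}$. The measure becomes $d\Delta\prod dw_i/|w_i|$, with $|b|\le|w_i|\le1$. Each excluded condition is a nontrivial linear congruence modulo $p$ on $\Delta$, which gives the claim.

*The integral over $\mathcal K^\circ$.* Here the $\Delta_i$ are units, so $I+vw=uq$ with $u\in N$ and $q\in K_p$ lower triangular. Consider the minor with rows $i,i+2,\dots,n$ and columns $i+1,\dots,n$. It shows that $u_{i,i+1}$ equals
$$y_i:=v_iw_{i+1}/\Delta_{i+1}.$$
Thus the integrand is $\psi(y_1+\dots+y_{n-1})$. All the $v_iw_i$ are units, so $\prod|y_i|=|v_1|=p^k>1$.

Conjugation by $\mathrm{diag}(1,t_2,\dots,t_{n-1},1)$, with units $t_i$, preserves $\mathcal K^\circ$ and its measure. It multiplies the $y_i$ by arbitrary units with product 1. The average of the integrand over this torus is therefore
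$$\sum_{\chi}\prod_{i=1}^{n-1}\mathfrak g(\chi,y_i),\qquad\mathfrak g(\chi,y)=\int_{\mathbb Z_p^\times}\psi(ty)\chi(t)\,d^\times t,$$
where $\chi$ runs over the characters of $\mathbb Z_p^\times$ and $d^\times t$ has mass 1.

The trivial character contributes $O(1/p)$, because some $|y_i|>1$. If $\chi$ has conductor $p^e$ with $e\ge1$, then $\mathfrak g(\chi,y)$ vanishes unless $|y|=p^e$, and it is then $O(p^{-e/2})$. So at most one $e$ occurs, and it contributes $O(p^{-e(n-3)/2})$.

This is $O(1/p)$ unless $n=4$ and $e=1$. In that case the whole average is $(p-1)^{-2}$ times a two-dimensional hyper-Kloosterman sum modulo $p$. By Deligne [De], that sum has modulus at most $3p$.

So the average is always $O(1/p)$. Since $\mathrm{vol}(\mathcal K^\circ)\le(k+1)^{n-2}$, this proves (c). ∎

**Proof of Theorem 4.** The factors $|b|_v^{1-n}$ cancel by the product formula. So the noncentral terms contribute
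$$\ll\|F\|^2\,T^{1-n+\varepsilon}\sum_{1\le c\le T^{2n}}f(c).$$
Here $f$ is multiplicative, with $f(p^k)=(k+1)^{n-2}$ for $p\mid mm'$, and $f(p^k)\ll(k+1)^{n-2}/p$ otherwise. By Rankin's trick,
$$\sum_{c\le T^{2n}}f(c)\le T^{2n\varepsilon}\prod_{p\nmid mm'}\big(1+O(p^{-1-\varepsilon})\big)\prod_{p\mid mm'}O(1)\ll T^{3n\varepsilon}.$$
Hence
$$\langle\mathcal P_m,\mathcal P_{m'}\rangle=\|F\|^2\big(\delta_{m,m'}+O(T^{1-n+\varepsilon})\big).$$
Inserting this in (4) and applying Cauchy–Schwarz proves the theorem for $m\le\epsilon_1T^{n-1}$. Replacing $T$ by a constant multiple gives the stated range. ∎

## 4. The continuous spectrum

For $\Pi=\pi_1\boxplus\dots\boxplus\pi_r$, put
$$R_j=\operatorname*{Res}_{s=1}L(s,\Pi\times\tilde\pi_j)=L(1,\pi_j,\mathrm{Ad})\prod_{k\ne j}L(1,\pi_k\times\tilde\pi_j).$$
Fix $0<\eta<1$. Call $\Pi\in\mathcal A(T)$ *exceptional* if $|R_j|\le T^{-\eta}$ for every $j$. For a cusp form this means $L(1,\phi,\mathrm{Ad})\le T^{-\eta}$.

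**Proposition 9.**

(a) The exceptional set has $\omega$-measure $O_\eta(T^{d_0+\varepsilon})$.

(b) The noncuspidal part of $\mathcal A(T)$ has $\omega$-measure $O(T^{d_0+\varepsilon})$.

*Proof.* (a) Let $\Pi$ be exceptional, and put $L_j(s)=L(s,\Pi\times\tilde\pi_j)$. The poles of $L_j$ are simple and lie at $s_{jk}=1+i(t_j-t_k)$, for those $k$ with $\pi_k^0=\pi_j^0$. For such $k$ we have $L_j(s)=L_k(s-it_j+it_k)$, so the residue at $s_{jk}$ is $R_k$. Thus
$$L_j^*(s)=L_j(s)-\sum_{k:\ \pi_k^0=\pi_j^0}\frac{R_k}{s-s_{jk}}$$
is entire.

Put $P=T^{n-1}$ and $x=P^{2n}$. On the line $\mathrm{Re}\,s=1+1/\log x$, (D) gives
$$L(s,\Pi\times\tilde\Pi)=\prod_jL_j(s)=\prod_jL_j^*(s)+O\big(T^{-\eta}(T+|s|)^\varepsilon\big).$$
Integrate against $\Gamma(s)x^s$, and move the integral of the entire part to $\mathrm{Re}\,s=\frac12$. We obtain
$$\sum_la_\Pi(l)e^{-l/x}\ll xT^{-\eta+\varepsilon}+x^{1/2}T^{n^2/4+\varepsilon}\ll_\eta xT^{-\eta/2}.\tag{10}$$

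Let $J\asymp P/\log P$ be the number of primes in $(P/2,P]$. Suppose that $\sum_{P/2<p\le P}a_\Pi(p)\ge J/2$. By (C), each term is at most $n^2P^{2\theta}=o(J)$. So the products of $2n$ distinct such primes contribute $\gg J^{2n}\gg x(\log T)^{-2n}$ to (10). This is a contradiction for large $T$.

Therefore every exceptional $\Pi$ satisfies
$$\sum_{P/2<p\le P}A_\Pi(p,1,\dots,1,p)=\sum_{P/2<p\le P}(a_\Pi(p)-1)\le-J/2 .$$
By Theorem 4, the exceptional set has measure $\ll T^{d+\varepsilon}/J\ll T^{d_0+2\varepsilon}$.

(b) Let $r\ge2$ and let $\Pi$ be nonexceptional. Choose $j$ with $|R_j|>T^{-\eta}$, and write $\Pi=\pi_j\boxplus\Pi'$. By the definitions and (D),
$$\frac1{\mathcal L(\Pi)}=\frac{L(1,\pi_j,\mathrm{Ad})^2}{|R_j|^2}\cdot\frac1{\mathcal L(\pi_j)\mathcal L(\Pi')}\ll_\eta\frac{T^{3\eta}}{\mathcal L(\pi_j)\mathcal L(\Pi')}.$$

The quantity $\mathcal L$ is invariant under twisting by $|\det|^{it}$. With $a=n_j$, the representation $\Pi$ is determined by an element of $\mathcal A_a(T)$, an element of $\mathcal A_{n-a}(T)$, and a twist $|t_j|\le T$. The measure $d\Pi$ factors accordingly, up to a constant.

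By (7), these $\Pi$ have measure
$$\ll_\eta T^{3\eta+d(a)+d(n-a)+1}=T^{d-a(n-a)+3\eta}\le T^{d_0+3\eta}.$$
Sum over the finitely many partitions and indices $j$, add (a), and take $\eta$ small. ∎

## 5. The spherical Kuznetsov formula

For $y\in\mathbb R_{>0}^{n-1}$, let $a(y)=\mathrm{diag}(t_1,\dots,t_n)$ with $t_i/t_{i+1}=y_i$ and $t_n=1$. Put
$$D(y)=\det a(y)=\prod_iy_i^{\,i},\qquad Q_k(y)=\frac{t_1\cdots t_k}{t_{n-k+1}\cdots t_n}.$$

Let $\mu$ be either $\mu_\Pi$ for some $\Pi\in\mathcal A$, or purely imaginary. Let $W_\mu$ be the $\mathrm{SO}(n)$-fixed Whittaker function of norm 1. By (A),
$$dP_\mu(y)=|W_\mu(a(y))|^2\,\delta(a(y))^{-1}D(y)\,d^\times y$$
is a probability measure, for a normalization of $d^\times y$ independent of $\mu$.

Write $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$. Stade's formula [St] states that
$$M_\mu(s):=\int D^{s-1}dP_\mu=\frac{\Gamma_{\mathbb R}(n)}{\Gamma_{\mathbb R}(ns)}\prod_{i,j}\frac{\Gamma_{\mathbb R}(s+\mu_i-\mu_j)}{\Gamma_{\mathbb R}(1+\mu_i-\mu_j)}.\tag{11}$$
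By positivity and Landau's theorem, the integral converges for $\mathrm{Re}\,s>2\theta$. For imaginary $\mu$ it converges for $\mathrm{Re}\,s>0$.

We also have, for each $A\in\mathbb N$,
$$\int y_i^{2A}\,dP_\mu\ll_A(1+\|\mu\|)^{2A}.\tag{12}$$
To see this, consider $\sum|X_1\cdots X_AW_\mu|^2$, summed over all words of length $A$ in the $E_{jk}$. This function is right $\mathrm O(n)$-invariant, and at $a(y)$ it is at least $(2\pi y_i)^{2A}|W_\mu(a(y))|^2$. Its integral over $N_{n-1}\backslash\mathrm{GL}_{n-1}(\mathbb R)$ is the eigenvalue of an invariant differential operator of order $2A$. This gives (12).

For $V\ge2$ and $\ell\ge1$, define
$$\mathcal R(V,\ell)=\{y:\ Q_k(y)>V\ell^{k(n-k)}\ \text{ for }1\le k<n\}.$$
Say that $h$ has *type* $\rho$ if $h(\mu)=\int_{\mathfrak a}g(\xi)e^{\mu\cdot\xi}d\xi$, with $g$ smooth, symmetric and supported in $\|\xi\|\le\rho$.

**Lemma 10.** There is a constant $c_n>0$ with the following property. Let $h$ have type $\rho$, let $V\ge e^{\sqrt n\rho}$, and let $\ell\ge(\prod m_im_i')^{1/n}$. Then for every Borel set $\mathcal B\subset\mathcal R(V,\ell)$,
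$$\int_{\mathcal A}h(\mu_\Pi)A_\Pi(m)\overline{A_\Pi(m')}\,P_{\mu_\Pi}(\mathcal B)\,d\omega=\delta_{m,m'}\,c_n\int_{\mathfrak a}h(i\nu)P_{i\nu}(\mathcal B)\beta(\nu)\,d\nu .$$

*Proof.* By the spherical Paley–Wiener theorem, $h$ is the transform of a smooth bi-$\mathrm{SO}(n)$-invariant function $f$ on $\mathrm{SL}_n(\mathbb R)$, supported where the Cartan coordinate has norm at most $\rho$. On this support every minor has modulus at most $e^{\sqrt n\rho}$.

Fix $y\in\mathcal B$. Let $g$ and $g'$ be $\tilde m^{-1}a(y)$ and $\tilde m'^{-1}a(y)$, scaled to determinant 1. Put $\psi_m(u)=\psi(\tilde mu\tilde m^{-1})$, and consider
$$\delta(\tilde m\tilde m')^{1/2}\iint_{(N(\mathbb Z)\backslash N(\mathbb R))^2}\ \sum_{\gamma\in\mathrm{SL}_n(\mathbb Z)}f(g^{-1}u^{-1}\gamma u'g')\,\overline{\psi_m(u)}\psi_{m'}(u')\,du\,du' .$$
By the spectral expansion and (B), this is a fixed positive multiple of
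$$\int_{\mathcal A}h(\mu_\Pi)A_\Pi(m)\overline{A_\Pi(m')}\,|W_{\mu_\Pi}(a(y))|^2\,d\omega .$$

By (F), in any contributing Bruhat cell other than the identity cell, some $\nabla_k(\gamma)$ is a nonzero integer. After $\tilde m$ is scaled to determinant 1, the product of its first $k$ entries is at most $(\prod m_i)^{k(n-k)/n}$. Hence
$$|\nabla_k(g^{-1}u^{-1}\gamma u'g')|\ge Q_k(y)\,\ell^{-k(n-k)}>V,$$
and these cells contribute nothing.

The identity cell vanishes unless $m=m'$. In that case it gives a fixed positive multiple of $\int_{N(\mathbb R)}f(a(y)^{-1}ua(y))\psi(u)\,du$. By the Whittaker–Plancherel theorem [Wa, Ch. 15], [GK2], this is a fixed positive multiple of
$$\int_{\mathfrak a}h(i\nu)\,|W_{i\nu}(a(y))|^2\beta(\nu)\,d\nu .$$
Multiply by $\delta(a(y))^{-1}D(y)$ and integrate over $\mathcal B$. Fubini's theorem applies by (7). ∎

We must now bound the mass of $P_\mu$ outside $\mathcal R(V,\ell)$, without assuming temperedness. Fix a smooth nonincreasing $v$ with $v=1$ on $[0,1]$ and $v=0$ on $[2,\infty)$. Put
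$$U_\mu(Y)=\int v(D/Y)\,dP_\mu .$$
For imaginary $\mu$, (11) and Stirling's formula give
$$U_{\mu}(Y)\le(2Y)^{1-\varepsilon}M_\mu(\varepsilon)\ll(Y/\tilde\beta(\mu))^{1-\varepsilon}.\tag{13}$$

**Lemma 11.** There is $B=B(n)>1$ such that, for $\mu=\mu_\Pi$ and $Y>0$,
$$U_\mu(Y)\le P_\mu(Y<D<2BY)+O\big(\min(1,Y/\tilde\beta(\mu))\big).$$

*Proof.* Choose $\Lambda>1$ with $(1+\Lambda^{2\theta-1})^{n^2}\le\frac32$. Then
$$\Xi(s):=\prod_{i,j}\big(1-\Lambda^{-s-\mu_i+\mu_j}\big)=1+\sum_{l=1}^{n^2}e_l\Lambda^{l(1-s)},\qquad\sum_l|e_l|\le\tfrac12 .$$
Let $\tilde v$ be the Mellin transform of $v$. For $2\theta<\sigma<1$, Mellin inversion gives
$$U_\mu(Y)+\sum_le_lU_\mu(\Lambda^lY)=\frac1{2\pi i}\int_{(\sigma)}\tilde v(1-s)\,Y^{1-s}\,\Xi(s)M_\mu(s)\,ds .$$
The factor $\Xi$ cancels the poles at $s=\mu_j-\mu_i$, so we may move the contour to $\mathrm{Re}\,s=0$.

Let $s=it$ and $\nu_{ij}=\mathrm{Im}(\mu_i-\mu_j)$. By Stirling's formula, the $(i,j)$ factor of $\Xi M_\mu$ is
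$$\ll(1+|t|)\,(1+|\nu_{ij}|)^{-1/2}\,e^{-\frac\pi4(|t+\nu_{ij}|-|\nu_{ij}|)} .$$
For $i\neq j$, the exponentials for $(i,j)$ and $(j,i)$ have product at most 1. Those with $i=j$ cancel the exponential growth of $1/\Gamma_{\mathbb R}(ns)$. Since $\tilde v$ decays rapidly, the integral is $O(Y/\tilde\beta(\mu))$.

Put $B=\Lambda^{n^2}$. As $U_\mu$ is nondecreasing, we get $U_\mu(Y)\le\frac12U_\mu(BY)+O(Y/\tilde\beta(\mu))$. Equivalently,
$$U_\mu(Y)\le U_\mu(BY)-U_\mu(Y)+O(Y/\tilde\beta(\mu)).$$
The difference on the right is at most $P_\mu(Y<D<2BY)$. Since also $U_\mu\le1$, the lemma follows. ∎

**Proposition 12.** Let $\mathcal R^c$ be the complement of $\mathcal R(V,\ell)$. Then
$$\int_{\mathcal A(T)}P_{\mu_\Pi}(\mathcal R^c)\,d\omega+\int_{\|\nu\|\le T}P_{i\nu}(\mathcal R^c)\beta(\nu)\,d\nu\ll V\ell^{n-1}T^{d_0+\varepsilon}.$$

*Proof.* If $\ell>T$, this follows from (7). Otherwise put
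$$T_1=T^{1+\varepsilon},\qquad Y=V\ell^{n-1}T_1^{d_0-(n-1)}\ge1 .$$
It suffices to prove the bound $O(YT^{n-1+\varepsilon})$.

By (12), the set where $\max y_i>T_1$ has $P_\mu$-measure $O(T^{-d})$ when $\|\mu\|\le T$. It contributes $O(1)$ to either integral.

Now let $\max y_i\le T_1$ and $D(y)>Y$. We have $Q_k=\prod y_i^{e_i}$ with $0\le e_i\le i$ and $\sum e_i=k(n-k)$. Therefore
$$Q_k(y)\ge T_1^{k(n-k)-d_0}D(y)>V\ell^{n-1}T_1^{k(n-k)-(n-1)}\ge V\ell^{k(n-k)}.$$
So such $y$ lie in $\mathcal R(V,\ell)$, and we may replace $P_\mu(\mathcal R^c)$ by $U_\mu(Y)$ in both integrals. The second integral is then $O(YT^{n-1+\varepsilon})$, by (13) and $\beta(\nu)\ll\tilde\beta(i\nu)$.

For the first integral we apply Lemma 11 and bound its two terms.

*The error term.* By Proposition 9 with $\eta=\varepsilon$, outside a set of measure $O(T^{d_0+\varepsilon})$ only cusp forms of weight at most $T^\varepsilon$ remain. So by (E),
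$$\int_{\mathcal A(T)}\min(1,Y/\tilde\beta)\,d\omega\ll T^{d_0+\varepsilon}+YT^\varepsilon\sum_{\|\mu_\phi\|\le T}\tilde\beta(\mu_\phi)^{-1}\ll YT^{n-1+\varepsilon}.$$

*The main term.* We may restrict to $\mathcal B=\{y:\max y_i\le T_1,\ Y<D<2BY\}$, which lies in $\mathcal R(V,\ell)$. Let $h_0$ be the Laplace transform of a nonnegative radial bump function of integral 1 with sufficiently small support. By (C), $h_0(\mu_\Pi/T)$ is real.

So $h_+(\mu)=4h_0(\mu/T)^2$ is nonnegative on $\mathcal A$ and at least 1 on $\mathcal A(T)$. Its type $\rho$ satisfies $e^{\sqrt n\rho}\le2$. Lemma 10 and (13) now give
$$\int_{\mathcal A(T)}P_{\mu_\Pi}(\mathcal B)\,d\omega\le c_n\int_{\mathfrak a}h_+(i\nu)\,U_{i\nu}(2BY)\,\beta(\nu)\,d\nu\ll YT^{n-1+\varepsilon}.\qquad∎$$

## 6. Proofs of the main results

**Proof of Theorem 1.** First let $h$ have type $\rho$ and satisfy (2) on $\mathcal S$. Apply Lemma 10 with $V=2e^{\sqrt n\rho}$, $\ell=(\prod m_im_i')^{1/n}$ and $\mathcal B=\mathcal R(V,\ell)$.

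Replace $P_\mu(\mathcal B)$ by 1 on both sides, using Proposition 12. Then remove the noncuspidal spectrum, using Proposition 9(b). Both propositions are applied at the scales $2^jT$ and summed using (2), and the Fourier coefficients are bounded by (C). The result is
$$\mathcal E(h)\ll e^{\sqrt n\rho}\,C(m,m')\,T^{d_0+\varepsilon}.\tag{14}$$

Now let $h$ be as in the theorem. We may multiply it by $\exp(t\sum\mu_i^2)$ and let $t\downarrow0$ at the end, by (7) and dominated convergence. So assume that $h$ decays rapidly. Then $h(\mu)=\int g(\xi)e^{\mu\cdot\xi}d\xi$ on $\mathcal S$, where $g$ is smooth and
$$g(\xi)=(2\pi)^{1-n}\int_{\mathfrak a}h(\sigma+i\nu)e^{-(\sigma+i\nu)\cdot\xi}d\nu\qquad\text{for any }\sigma\in\mathfrak a\text{ with }\|\sigma\|\le2\sqrt n .$$

Take a smooth, compactly supported partition of unity $\sum_x\chi(\xi-x)=1$, with $x$ running over a lattice in $\mathfrak a$. Let $h_x$ be the Laplace transform of $g(\xi)\chi(\xi-x)$, and let $\hat\chi$ be that of $\chi$. Then
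$$h_x(\mu)=(2\pi)^{1-n}\int_{\mathfrak a}h(\sigma+i\nu)\,e^{(\mu-\sigma-i\nu)\cdot x}\,\hat\chi(\mu-\sigma-i\nu)\,d\nu .$$
Choose $\sigma$ of length $2\sqrt n$ in the direction of $x$. On $\mathcal S$ we have $\|\mathrm{Re}\,\mu\|\le\sqrt n/2$, so
$$h_x(\mu)\ll e^{-\frac32\sqrt n\|x\|}(1+\|\mu\|/T)^{-d-1}.$$
The symmetrization of $h_x$ has type $\|x\|+O(1)$, and these symmetrizations sum to $h$. Applying (14) to each and summing over $x$ proves the theorem. ∎

**Proof of Theorem 2.** Let $g(\mu)=\pi^{-(n-1)/2}\exp(\sum\mu_i^2)$, so that $\int_{\mathfrak a}g(\mu-i\nu)d\nu=1$ for all $\mu\in\mathfrak a_{\mathbb C}$. The function
$$h^\flat(\mu)=\int_{\mathfrak a}h(i\nu)\,g(\mu-i\nu)\,d\nu$$
satisfies the hypotheses of Theorem 1, up to a constant factor.

For $\mu\in\mathcal S$, join $\mu$ to $i\nu'$ along the segment, in steps whose imaginary parts have length $\frac12$, the last possibly shorter. This shows that
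$$|h(\mu)-h(i\nu')|\ll\int_{\|\nu-\mathrm{Im}\,\mu\|\le\|\nu'-\mathrm{Im}\,\mu\|+1}\mathrm{osc}_h(\nu)\,d\nu .$$
Integrating against $|g(\mu-i\nu')|$ gives
$$|h(\mu)-h^\flat(\mu)|\ll\int_{\mathfrak a}\mathrm{osc}_h(\nu)\,(1+\|\nu-\mathrm{Im}\,\mu\|)^{-2d-2}d\nu .$$

Let $g_0(\mu)=(B_0^2-\sum\mu_i^2)^{-d-1}$, with $B_0$ large in terms of $n$. On the tube, $g_0$ is holomorphic and has argument $O(1/B_0)$. So $\mathrm{Re}\,g_0\asymp|g_0|\asymp(1+\|\mu\|)^{-2d-2}$ there. Put
$$h^\sharp(\mu)=\int_{\mathfrak a}\mathrm{osc}_h(\nu)\,g_0(\mu-i\nu)\,d\nu .$$
Then $h^\sharp$ also satisfies the hypotheses of Theorem 1 up to a constant, and $|h-h^\flat|\ll\mathrm{Re}\,h^\sharp$ on $\mathcal S$. Theorem 1 with $m=m'=(1,\dots,1)$ gives
$$\sum_\phi\frac{|h-h^\flat|(\mu_\phi)}{L(1,\phi,\mathrm{Ad})}+\int_{\mathfrak a}|h-h^\flat|(i\nu)\,\beta(\nu)\,d\nu\ll T^{d_0+\varepsilon}+\Omega(h).$$
Together with (C), this bounds $\mathcal E(h-h^\flat)$. Theorem 1 bounds $\mathcal E(h^\flat)$. ∎

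**Proof of Corollary 3.** Theorem 2 gives (1). The deduction of equidistribution is Zhou's [Zh]. By (C), the tuples $(\alpha_\phi(p_j))_j$ lie in a fixed compact set of conjugacy classes on which $\bar\alpha$ is a permutation of $\alpha^{-1}$. We may take this set to contain the classes of $\mathrm{SU}(n)^s$.

On this set, the products of irreducible characters span an algebra that is closed under conjugation and separates points. Each such product is a coefficient $A_\phi(m)$, and its Haar integral is $\delta_{m,(1,\dots,1)}$. So (1) gives the limit on this algebra. The Stone–Weierstrass theorem and the positivity of the weights extend it to all continuous $f$.

A polynomial $f$ is a finite linear combination of the $A_\phi(m)$. The first rate therefore follows from Theorem 1, since $M_T\asymp T^d$. For the indicator of $\mathrm{Re}\,\lambda\le T^2$ we have $M_T\asymp T^d$ and $\Omega\ll T^{d-1}$. For the window we have $M_T\asymp H^{n-1}T^{d_0}$ and $\Omega\ll H^{n-2}T^{d_0}$. Theorem 2 then gives the other two rates. ∎

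**Proof of Corollary 5.** Part (a) follows from Proposition 9(a), since each form counted has weight at least $T^\eta$.

For (b), let $s_j$ be the character of $\mathrm{Sym}^j$ at $\alpha_\phi(p)$, with $s_j=0$ for $j<0$. Let $l$ be maximal with $p^l\le T^{n-1}$. By Pieri's rule,
$$|s_j|^2=\sum_{0\le i\le j}A_\phi(p^i,1,\dots,1,p^i).$$
So Theorem 4 and the bound $L(1,\phi,\mathrm{Ad})\ll T^\varepsilon$ give $\sum_{\|\mu_\phi\|\le T}|s_j|^4\ll T^{d+\varepsilon}$ for $j\le l$.

Let $\alpha_1$ be the Satake parameter of largest modulus. The identity
$$\prod_{i\ge2}(1-\alpha_iX)\sum_js_jX^j=\sum_j\alpha_1^jX^j$$
gives $|\alpha_1|^l\ll_p\max_{l-n<j\le l}|s_j|$. Hence $\sum_{\|\mu_\phi\|\le T}|\alpha_1|^{4l}\ll_pT^{d+\varepsilon}$, which proves (b). ∎

## References

- [AB] E. Assing, V. Blomer, *The density conjecture for principal congruence subgroups*, Duke Math. J. 173 (2024).
- [ABN] E. Assing, V. Blomer, P. Nelson, *Local analysis of the Kuznetsov formula and the density conjecture*, arXiv:2404.05561.
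- [AJ] E. Assing, S. Jana, *On the spectral aspect density hypothesis and application*, arXiv:2504.12150.
- [Ba] E. M. Baruch, *A proof of Kirillov's conjecture*, Ann. of Math. 158 (2003).
- [Bl1] V. Blomer, *Applications of the Kuznetsov formula on GL(3)*, Invent. Math. 194 (2013).
- [Bl2] V. Blomer, *Density theorems for GL(n)*, Invent. Math. 232 (2023).
- [BBR] V. Blomer, J. Buttcane, N. Raulf, *A Sato–Tate law for GL(3)*, Comment. Math. Helv. 89 (2014).
- [Br] R. Bruggeman, *Fourier coefficients of cusp forms*, Invent. Math. 45 (1978).
- [De] P. Deligne, *Applications de la formule des traces aux sommes trigonométriques*, in SGA 4½.
- [FM] T. Finis, J. Matz, *On the asymptotics of Hecke operators for reductive groups*, Math. Ann. 380 (2021).
- [Fr] S. Friedberg, *Poincaré series for GL(n): Fourier expansion, Kloosterman sums, and algebreo-geometric estimates*, Math. Z. 196 (1987).
- [GK1] D. Goldfeld, A. Kontorovich, *On the GL(3) Kuznetsov formula with applications to symmetry types of families of L-functions*, in Automorphic Representations and L-functions (2013).
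- [GK2] D. Goldfeld, A. Kontorovich, *On the determination of the Plancherel measure for Lebedev–Whittaker transforms on GL(n)*, Acta Arith. 155 (2012).
- [GSW1] D. Goldfeld, E. Stade, M. Woodbury, *An orthogonality relation for GL(4,ℝ)*, Forum Math. Sigma 9 (2021).
- [GSW2] D. Goldfeld, E. Stade, M. Woodbury, *An asymptotic orthogonality relation for GL(n,ℝ)*, arXiv:2212.14534.
- [JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic representations I*, Amer. J. Math. 103 (1981).
- [Ja] S. Jana, *Applications of analytic newvectors for GL(n)*, arXiv:2001.09640.
- [Ke] A. Kemarsky, *A note on the Kirillov model for representations of GL_n(ℂ)*, C. R. Math. 353 (2015).
- [LM] E. Lapid, W. Müller, *Spectral asymptotics for arithmetic quotients of SL(n,ℝ)/SO(n)*, arXiv:0711.2925.
- [Li] X. Li, *Upper bounds on L-functions at the edge of the critical strip*, IMRN (2010).
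- [LRS] W. Luo, Z. Rudnick, P. Sarnak, *On the generalized Ramanujan conjecture for GL(n)*, Proc. Sympos. Pure Math. 66 (1999).
- [MT] J. Matz, N. Templier, *Sato–Tate equidistribution for families of Hecke–Maass forms on SL(n,ℝ)/SO(n)*, arXiv:1505.07285.
- [Ne] P. Nelson, *Bounds for standard L-functions*, arXiv:2109.15230.
- [Sh] F. Shahidi, *On certain L-functions*, Amer. J. Math. 103 (1981).
- [St] E. Stade, *Archimedean L-factors on GL(n)×GL(n) and generalized Barnes integrals*, Israel J. Math. 127 (2002).
- [Ste] G. Stevens, *Poincaré series on GL(r) and Kloostermann sums*, Math. Ann. 277 (1987).
- [Th] J. Thorner, *Power sums and Siegel-type zero-free regions for L-functions*, arXiv:2608.12257.
- [Wa] N. Wallach, *Real Reductive Groups II*, Academic Press, 1992.
- [Wo] T. A. Wong, *A vertical Sato–Tate law for GL(4)*, arXiv:2509.13256.
- [Zh] F. Zhou, *Weighted Sato–Tate vertical distribution of the Satake parameter of Maass forms on PGL(N)*, Ramanujan J. 35 (2014).
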